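# Orderability up to conjugation: a general topological criterion and the classification in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cieliebak, Eliashberg and Polterovich proved that the complement of a linear subcritical isotropic sphere in the standard contact sphere is orderable up to conjugation. We prove this for the interior of every compact contact manifold with convex boundary that is not homologically a product. No fillability hypothesis is needed. We also show that every non-orderable manifold convex at infinity is tight, and that its product with $T^*S^1$ is the contactization of a Liouville manifold. In dimension three this gives a complete classification for convex boundary: the only non-orderable manifolds are the contactizations of Liouville surfaces.

## 1. Introduction

### Definitions

Contact manifolds are cooriented and have dimension $2n-1\ge3$. Let $(U,\ker\alpha)$ be connected and noncompact. Let $\mathcal G$ be its group of compactly supported contactomorphisms and $G$ the identity component. Writing $g^*\alpha=c_g\alpha$, the adjoint action on Hamiltonians is
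$$\mathrm{Ad}_gH=(c_gH)\circ g^{-1}.$$

Following [CEP], $U$ is *convex at infinity* if there is a contact embedding $\sigma:U\to U$ with relatively compact image which is isotopic to the identity through contact embeddings. The cone $\mathfrak g^+$ consists of the nonnegative $H\in C_c^\infty(U)$ that are positive on $\sigma(U)$ for some such $\sigma$. By [CEP, Lemma 1.4],
$$\text{for all }F\in C_c^\infty(U),\ H\in\mathfrak g^+\text{ there are }a\in G,\ C>0\text{ with }\mathrm{Ad}_aF\le CH.\tag{1}$$

We call $U$ *non-orderable* if, for some $g\in G$,
$$\mathrm{Ad}_gH\le tH\quad\text{for some }H\in\mathfrak g^+\text{ and }0<t<1.\tag{2}$$
Equivalently, every element of $\mathfrak g^+$ can be conjugated below every other [CEP, Lemma 1.7]. Otherwise $U$ is *orderable*. We omit the words "up to conjugation" throughout.

A *contactization* means $(\widehat V\times\mathbb R,\ker(\lambda+dz))$, where $(\widehat V,\lambda)$ is the completion of a Liouville domain $V$.

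A compact contact manifold $W$ has *convex boundary* if some contact vector field $Y$ points outward along $\partial W$. Its interior is then convex at infinity. The positive and negative regions of the boundary are
$$R_\pm=\{x\in\partial W:\pm\alpha(Y)\ge0\}.$$

### Previous results

Cieliebak, Eliashberg and Polterovich proved two results.

* Contactizations are non-orderable [CEP, Proposition 1.9].
* If $\Pi_k\subset\mathbb R^{2n}$ is an isotropic coordinate subspace of dimension $1\le k<n$, then $S^{2n-1}\setminus\Pi_k$ is orderable, and this is detected by a capacity-like function $w$ [CEP, Theorem 1.11].

The second is their main theorem. Its proof computes the symplectic homology of hyperboloids in $\mathbb R^{2n}$. I know of no more general published criterion for noncompact manifolds. De Groote [DG] studied the related question for contactomorphism groups of certain contact annuli. The group question is not treated here.

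### New results

**Theorem A.** *Let $W$ be a compact connected contact manifold with nonempty convex boundary. Suppose that $H_*(W,R_+;\mathcal L)\neq0$ or $H_*(W,R_-;\mathcal L)\ne0$ for some local system $\mathcal L$ of abelian groups. Then $U=\operatorname{int}W$ is orderable. More precisely, there is a surjective function $w:\mathfrak g^+\to(0,\infty)$ such that*
$$w(\mathrm{Ad}_gH)=w(H),\qquad w(tH)=t^{-2}w(H),\qquad H\le F\Rightarrow w(H)\ge w(F)$$
*for all $t>0$ and all $g$ in the full group $\mathcal G$.*

*Consequently, if $U$ is non-orderable, then $\partial W$ and $R_\pm$ are connected, the maps $H_*(R_\pm;\mathbb Z)\to H_*(W;\mathbb Z)$ are isomorphisms, and the maps $\pi_1R_\pm\to\pi_1W$ are surjective with perfect kernel.*

The next theorem is a stable converse to [CEP, Proposition 1.9]. It needs no convex boundary.

**Theorem B.** *Let $U$ be convex at infinity and non-orderable. Then $(U\times T^*S^1,\ker(\alpha+p\,dq))$ is contactomorphic to a contactization, and $U$ is tight.*

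In dimension three, with convex boundary, no stabilization is needed.

**Theorem C.** *Let $W$ be a compact connected contact $3$-manifold with nonempty convex boundary. The following are equivalent.*

1. *$\operatorname{int}W$ is non-orderable.*
2. *$W$ is tight and $(W,R_+)\cong(R_+\times[0,1],R_+\times\{1\})$, up to rounding corners.*
3. *$\operatorname{int}W$ is contactomorphic to a contactization.*

**Corollary D.** *Let $\Lambda$ be a nonempty closed isotropic submanifold of a closed connected contact manifold $M$, and suppose that $M\setminus\Lambda$ is non-orderable.*

1. *$\Lambda$ is connected. If it is a point, then $M$ is a homotopy sphere.*
2. *If $M$ is an integral homology sphere, with any contact structure, then $\Lambda$ is a point or a Legendrian integral homology sphere with Thurston–Bennequin number $\pm1$.*

*In the standard $S^{2n-1}$, the complement of a nonempty closed subcritical isotropic submanifold is non-orderable if and only if the submanifold is a single point. In the standard $S^3$, the complement of a Legendrian link is non-orderable if and only if the link is the standard Legendrian unknot.*

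The main theorem of [CEP] is the case of the linear spheres $S^{k-1}\subset S^{2n-1}$. We do not claim an unstabilized classification in dimensions above three.

### Method and credits

We turn (2) into a contraction of all of $U$ with prescribed behaviour at infinity. The quotient of the symplectization by this contraction is a Liouville manifold; this is a version of Huang's construction [Hu]. The control at infinity makes it a filling of a circle-invariant contact structure on $\partial W\times S^1$.

We determine the homology of this filling by the Eliashberg–Floer–McDuff method [Mc, BGZ]. Section 3 adapts the argument of Bowden, Gironella and Moreno [BGM] for fillings of Bourgeois manifolds, which uses the cap of [MNW]. Theorem B rests on a contact version of Mather's mapping torus trick.

## 2. Contractions

Let $W$ have convex boundary $\Sigma$. The flow of $Y$ gives a collar on which $Y=\partial_s$. We choose $\alpha$ so that on this collar
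$$\alpha=\beta+h\,ds,\qquad\beta\in\Omega^1(\Sigma),\quad h\in C^\infty(\Sigma).$$
The same formula extends $\alpha$ to the completion $\widehat W=W\cup(\Sigma\times[0,\infty))$. Put $W_b=W\cup(\Sigma\times[0,b])$.

**Lemma 2.1** (cf. [CEP, Example 1.2]). *The manifolds $\widehat W$ and $\operatorname{int}W$ are contactomorphic. In particular, suppose that a complete contact vector field on $N$ points out of a compact domain $B$, and that all its backward trajectories enter $B$. Then $N\cong\operatorname{int}B$.*

*Proof.* Choose $s_1<s_2<\dots\to0$ in the collar. The time-one map of a cut-off of $\partial_s$ is a contactomorphism
$$\Sigma\times[s_j,s_{j+1}]\to\Sigma\times[s_j,s_{j+1}+1]$$
which is the identity near the left end and a translation near the right end. After composing with translations, these maps glue to a contactomorphism $\operatorname{int}W\to\widehat W$. In the second statement, the flow identifies $N$ with $\widehat B$. ∎

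**Lemma 2.2.** *Let $U$ be convex at infinity. There are a compact exhaustion $K_0\subset K_1\subset\cdots$, with $K_0$ containing any prescribed compact set, and a contactomorphism $\psi$ of $U$, contact isotopic to the identity, such that*
$$\psi=\mathrm{id}\ \text{near }K_0,\qquad\psi(K_{j+1})\subset K_j\quad(j\ge1).$$
*If $U=\widehat W$, we can arrange that $\psi(x,s)=(x,s-1)$ for large $s$.*

*Proof.* For $\widehat W$, take $K_j=W_{b+j}$ with $b$ large. Let $\psi$ be the time-one map of a contact vector field that vanishes near $W_b$ and equals $-\partial_s$ for $s\ge b+\frac12$.

For general $U$, we first prove a claim. *For each compact $K$ there is a compact $K'$ such that every compact set can be moved into $K'$ by a compactly supported contact isotopy that fixes a neighbourhood of $K$ pointwise.*

Let $\sigma_t$ join the identity to $\sigma$. By contact isotopy extension, some compactly supported contact isotopy $a_t$ agrees with $\sigma_t$ near $K$. The embeddings $a_t^{-1}\sigma_t$ are the identity near $K$. Let $K'$ be the closure of $a_1^{-1}\sigma_1(U)$. For any compact $K''$, isotopy extension applied to $a_t^{-1}\sigma_t$ on $K\cup K''$ proves the claim.

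Now choose inductively an exhaustion with $K_j\cup K_j'\subset\operatorname{int}K_{j+1}$, and contact isotopies supported in $K_{j+3}\setminus K_j$ whose time-one maps satisfy
$$g_j(K_{j+2})\subset K_{j+1}.$$
Here $g_j$ is chosen after $K_{j+2}$ and before $K_{j+3}$. Each $g_j$ maps every $K_m$ into itself.

For fixed $i\in\{0,1,2\}$, the supports with $j\equiv i\pmod3$ are disjoint and locally finite. So $\psi_i=\prod_{j\equiv i}g_j$ is a contactomorphism, contact isotopic to the identity. Take $\psi=\psi_0\psi_1\psi_2$. ∎

Call a coorientation-preserving contactomorphism $f$ of $U$ a *contraction* if there is a compact set $K$ such that $f(K)\subset K$, $c_f\le\frac12$ on $K$, and every compact set is mapped into $K$ by some positive iterate of $f$. On each compact set we then have
$$c_{f^j}\le C\,2^{-j}\qquad(j\ge0),\tag{3}$$
with $C$ depending on the set.

**Proposition 2.3.** *Let $U$ be convex at infinity, and suppose that (2) holds for some $g\in\mathcal G$. Then $U$ has a contraction $f$ with the following properties.*

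* *If $g\in G$, then $f$ is contact isotopic to the identity.*
* *If $U=\widehat W$, then $f(x,s)=(x,s-T)$ for some $T>0$ and all large $s$.*

*Proof.* Apply Lemma 2.2 with $K_0\supset\operatorname{supp}H$. Choose $F\in C_c^\infty(U)$ equal to $2\max H$ on $K_1$. With $a$ and $C$ from (1), we have $\mathrm{Ad}_{g^ma}F\le Ct^mH\le H$ for large $m$. Put $e=g^ma$. The inequality reads
$$c_e(x)F(x)\le H(e(x)).$$
Hence $e(K_1)\subset K_0$ and $c_e\le\frac12$ on $K_1$.

Choose an integer $T\geq1$ with $\operatorname{supp}e\subset K_T$, and put $f=e\circ\psi^T$. Near $K_0$ we have $f=e$, so $f(K_0)\subset K_0$ and $c_f\le\frac12$ on $K_0$. Moreover,
$$f(K_{T+1})\subset e(K_1)\subset K_0,\qquad f(K_{j+1})\subset e(K_j)=K_j\quad(j\ge T).$$
Thus $f$ is a contraction. The two additional properties follow from those of $e$ and $\psi$. ∎

## 3. Fillings of circle-invariant contact manifolds

Let $\Sigma^{2n-2}$ be closed and nonempty, but possibly disconnected. Let $\beta+h\,ds$ be an invariant contact form on $\Sigma\times S^1$, where $S^1=\mathbb R/T\mathbb Z$. Put $R_\pm=\{\pm h\ge0\}$ and $\Gamma=\{h=0\}$.

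We recall some standard facts [Gi]. The set $\Gamma$ is a regular level, it meets every component of $\Sigma$, and $\gamma=\beta|_\Gamma$ is a contact form. After multiplying the contact form by a positive function on $\Sigma$, we may assume that for some $\epsilon>0$,
$$\{|h|<\epsilon\}=\Gamma\times(-\epsilon,\epsilon)_h,\qquad\text{and the form there is }\gamma+h\,ds.\tag{4}$$
Indeed, the characteristic foliation of $\Sigma$ is transverse to $\Gamma$, and in its flow coordinates $\beta$ is a positive multiple of $\gamma$. Divide by this multiple and use the new $h$ as a coordinate.

**Proposition 3.1.** *Let $(X^{2n},d\lambda)$ be a connected exact symplectic manifold obtained by attaching the end*
$$\bigl([1,\infty)_r\times\Sigma\times S^1,\ \lambda=r(\beta+h\,ds)\bigr)$$
*to a compact manifold with boundary $\Sigma\times S^1$. Suppose that some $\eta\in H^1(X;\mathbb Z)$ takes the value $1$ on all circles $\{\mathrm{pt}\}\times S^1$. Then, for every local system $\mathcal L$ on $X$,*
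$$H_*(X,\{1\}\times R_\pm\times S^1;\mathcal L)=0.$$

*Proof.* Moving the hypersurface $\{r=1\}$ along the Liouville flow, we may assume (4).

**Step 1: capping.** On the end, $I=rh$ is a moment map for the free circle action. Fix $L>\max|h|$. Then $\pm L$ are regular values of $I$, and their level sets lie in $\{r>1\}$.

Perform the symplectic cut [Le]: delete $\{|I|>L\}$ and collapse the circles in $\{I=\pm L\}$. The result is a connected symplectic manifold $(\overline X,\omega)$ containing disjoint, properly embedded, codimension-two symplectic submanifolds
$$D_\pm=\{I=\pm L\}/S^1.$$
The form $\omega$ is exact on $\overline X\setminus(D_+\cup D_-)$. It is also exact on $D_\pm$, with primitive $r\beta$.

Fix $r_0>\max(1,L/\epsilon)$. On $\{r\ge r_0,\ |I|\le L\}$, formula (4) gives $\lambda=r\gamma+I\,ds$. So the part $\{r\geq r_0\}$ of $\overline X$ is a symplectic product
$$\mathcal N=\bigl([r_0,\infty)\times\Gamma,\ d(r\gamma)\bigr)\times S^2,$$
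in which $D_\pm$ correspond to the two poles. The complement of $\mathcal N$ is relatively compact.

Choose a compatible almost complex structure $J$ for which $D_\pm$ are complex. On $\mathcal N$, require it to be the product of a cylindrical structure and the standard structure on $S^2$. Call the holomorphic spheres $\{\mathrm{pt}\}\times S^2\subset\mathcal N$ *fibres*. Fix a component $\Gamma_1$ of $\Gamma$, and let $A$ be the homology class of the fibres over it. Then $A\cdot D_\pm=1$ and $c_1(A)=2$.

**Step 2: no bubbling.** Let $v$ be a nonconstant $J$-sphere. By exactness, $v$ is not contained in $D_+\cup D_-$ and is not disjoint from it. Its intersections with $D_\pm$ are therefore isolated and have positive index, with index one exactly at transverse intersections [CM, §7].

Remove small discs around the intersection points and evaluate $\eta$ on the boundary of the remaining surface. The result is zero. The meridians of $D_+$ and $D_-$ are circle orbits with opposite orientations. Hence
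$$v\cdot D_+=v\cdot D_-\ge1.$$
So $A$ is not a sum of two or more classes of nonconstant $J$-spheres. Every $J$-sphere in class $A$ is simple, and meets each of $D_\pm$ exactly once, transversally.

**Step 3: the moduli space.** The function $r$ is plurisubharmonic on $\mathcal N$. By the maximum principle, a $J$-sphere meeting $\{r>r_0\}$ lies in $\mathcal N$. A $J$-sphere in $\mathcal N$ has constant projection to the exact factor, so if its class is $A$ it is a fibre.

Fibres are Fredholm regular, because their linearized operator is the standard $\bar\partial$ on $TS^2\oplus\mathbb C^{n-1}$. Every other sphere in class $A$ has an injective point in the relatively compact open set $\overline X\setminus(\mathcal N\cup D_+\cup D_-)$. A generic change of $J$ in this set makes all spheres in class $A$ regular [MS, §§3.1–3.2], and preserves the requirements of Step 1.

The space $\mathcal M$ of unparametrized spheres in class $A$ is then an oriented manifold of dimension $2n+2c_1(A)-6=2n-2$. The space $\mathcal C$ of such spheres with one marked point is an oriented $S^2$-bundle over $\mathcal M$, with evaluation map
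$$\mathrm{ev}:\mathcal C\to\overline X.$$

For $r_1>r_0$, a sphere in class $A$ that meets the compact set $\overline X\setminus\{r>r_1\}$ is contained in it. By Gromov compactness [MS, Ch. 5] and Step 2, these spheres form a compact set $\mathcal M_1$. Thus $\mathrm{ev}$ is proper.

The map $\mathrm{ev}$ is a diffeomorphism over $(r_0,\infty)\times\Gamma_1\times S^2$. Since $\overline X$ is connected, $\mathrm{ev}$ has degree $\pm1$ and is surjective. It follows that the fibres over every component of $\Gamma$ have class $A$, and that $\mathrm{ev}$ is a diffeomorphism over all of $\{r>r_0\}$. Fix $r_1>r_0$. Then $\mathcal M_1$ is a compact manifold with boundary $\{r_1\}\times\Gamma$.

**Step 4: a bundle of annuli.** Near $D_\pm$, the nonnegative function $L\mp I$ vanishes exactly on $D_\pm$ and has nondegenerate normal Hessian. By Step 2, its pullback to a sphere of $\mathcal M_1$ has a single zero, which is a nondegenerate minimum. By compactness of $\mathcal M_1$, we can choose $L'\in(\max|h|,L)$ so close to $L$ that each of these spheres is transverse to $\{I=\pm L'\}$, and the preimage of $\{\pm I\ge L'\}$ in it is a disc.

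Put
$$P=\overline X\setminus\bigl(\{r>r_1\}\cup\{|I|>L'\}\bigr)\subset X.$$
This is a compact connected manifold with corners. Its faces are
$$P_\pm=P\cap\{I=\pm L'\},\qquad P_0=P\cap\{r=r_1\}.$$
Let $Q,Q_\pm,Q_0$ be the preimages of $P,P_\pm,P_0$ under $\mathrm{ev}$. Then $Q\to\mathcal M_1$ is a bundle of annuli, $Q_\pm$ are its two bundles of boundary circles, and $Q_0$ is its part over $\partial\mathcal M_1$. In particular, the inclusions $Q_\pm\subset Q$ are homotopy equivalences. The map $\mathrm{ev}:(Q,\partial Q)\to(P,\partial P)$ has degree $\pm1$.

**Step 5: duality.** By Poincaré–Lefschetz duality, every $x\in H_*(P,P_+;\mathcal L)$ equals $y\cap[P]$ for some $y\in H^*(P,P_-\cup P_0;\mathcal L)$. By naturality of the cap product,
$$x=\pm\,\mathrm{ev}_*(\mathrm{ev}^*y\cap[Q]),\qquad\mathrm{ev}^*y\cap[Q]\in H_*(Q,Q_+;\mathrm{ev}^*\mathcal L)=0.$$
So $H_*(P,P_+;\mathcal L)=0$.

Decreasing $r$ to $1$ deformation retracts both $P$ and $X$ onto $X\setminus\{r>1\}$. It carries $P_+$ homeomorphically onto $\{1\}\times\{h\ge L'/r_1\}\times S^1$. Since $L'/r_1<\epsilon$, this is a deformation retract of $\{1\}\times R_+\times S^1$. This proves the claim for $R_+$. The argument for $R_-$ is the same. ∎

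## 4. Proof of Theorem A

Identify $U$ with $\widehat W$ by Lemma 2.1. Suppose that (2) holds for some $g\in\mathcal G$. We first show that
$$H_*(W,R_\pm;\mathcal L)=0\quad\text{for every local system }\mathcal L.\tag{5}$$

Take $f$ from Proposition 2.3, and choose $s_0\ge T$ with $f(x,s)=(x,s-T)$ for $s\ge s_0$. Since $f$ is a bijection, $f(W_b)=W_{b-T}$ for $b\ge s_0$.

**The quotient.** On the symplectization $SU=(0,\infty)_r\times U$, the lift
$$\tilde f(r,x)=\bigl(r/c_f(x),f(x)\bigr)$$
preserves $\lambda=r\alpha$. By (3),
$$r\circ\tilde f^{\,j}\to\infty\quad\text{uniformly on compact sets as }j\to+\infty.\tag{6}$$
So $\tilde f$ generates a free and proper $\mathbb Z$-action. Let $\pi:SU\to X$ be the quotient map. Then $(X,d\lambda)$ is a connected exact symplectic manifold.

On $\{s>s_0\}$, the map $\tilde f^{-1}$ is the translation $s\mapsto s+T$. Hence
$$E=\pi(\{s>s_0\})=(0,\infty)_r\times\Sigma\times(\mathbb R/T\mathbb Z)$$
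is an open subset of $X$ on which $\lambda=r(\beta+h\,ds)$. Write $E_{\ge1}$ and $E_{>1}$ for its parts with $r\ge1$ and $r>1$.

*The set $E_{\ge1}$ is closed in $X$.* Its preimage is the union of the closed set $\{r\ge1,\ s\ge s_0\}$ and the closed sets
$$\tilde f^{\,j}(\{r\ge1,\ s_0\le s\le s_0+T\}),\qquad j\ge0.$$
By (3), this family is locally finite.

*The set $X\setminus E_{>1}$ is compact.* Put $W'=W_{s_0+T}$. Every point of $X\setminus E_{>1}$ has a representative $(r,x)$ with $r\le1$ and $x\in W'$. For points of $E$ this is clear. For any other point, the whole $f$-orbit of $x$ lies in $W_{s_0}$, and the $r$-coordinate $r\,c_{f^j}(f^{-j}x)$ of $\tilde f^{-j}(r,x)$ tends to zero by (3).

The forward iterates of such a representative stay over $W'$. By (6), there is a last one with $r\le1$. It lies in $[m,1]\times W'$, where $m=\min_{W'}c_f>0$. Thus the closed set $X\setminus E_{>1}$ is contained in the image of a compact set.

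**Vanishing of homology.** The two facts just proved show that $X$ is a compact manifold with the end $E_{\ge1}$ attached along its boundary. The infinite cyclic covering $\pi$ defines a class $\eta$ which, for a suitable choice of sign, equals $1$ on all circles $\{\mathrm{pt}\}\times\mathbb R/T\mathbb Z$. So Proposition 3.1 applies.

Put $B_\pm=\{1\}\times R_\pm\times\mathbb R/T\mathbb Z$. Its preimage $\pi^{-1}B_\pm\cong R_\pm\times\mathbb R$ deformation retracts onto $\{1\}\times R_\pm\times\{s_0+1\}$. Hence $(SU,\pi^{-1}B_\pm)\simeq(W,R_\pm)$.

Given a local system $\mathcal L$ on $W\simeq SU$, let $\pi_!\mathcal L$ be the local system on $X$ obtained by taking direct sums over the fibres of $\pi$. Lifting singular simplices gives
$$H_*(W,R_\pm;\mathcal L)\cong H_*(SU,\pi^{-1}B_\pm;\mathcal L)\cong H_*(X,B_\pm;\pi_!\mathcal L)=0.$$
This proves (5). So under the hypothesis of Theorem A, inequality (2) fails for every $g\in\mathcal G$.

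**The function $w$.** The cone $\mathfrak g^+$ is $\mathcal G$-invariant, as one sees by replacing $\sigma$ with $g\sigma g^{-1}$. As in [CEP, §4], fix $H_0\in\mathfrak g^+$ and put
$$\rho(H)=\inf\{t>0:\mathrm{Ad}_gH\le tH_0\text{ for some }g\in\mathcal G\}.$$
This is finite by (1). Also by (1), $\mathrm{Ad}_aH_0\le CH$ for some $a$ and $C$. If $\mathrm{Ad}_gH\le tH_0$, then $\mathrm{Ad}_{ag}H\le tCH$, which forces $tC\ge1$. Thus $\rho(H)>0$.

The function $\rho$ is $\mathcal G$-invariant, monotone and homogeneous of degree one. So $w=\rho^{-2}$ has all the required properties.

**The consequences.** If $U$ is non-orderable, then (5) holds. Taking $\mathcal L=\mathbb Z$ gives the homology isomorphisms, and shows that $R_\pm$ are connected. Since $\Gamma\subset R_+$ meets every component of $\partial W$, the boundary is connected too.

Taking $\mathcal L=\mathbb Z[\pi_1W]$ shows that the preimage of $R_\pm$ in the universal cover of $W$ is connected and has $H_1=0$. This says that $\pi_1R_\pm\to\pi_1W$ is surjective with perfect kernel. ∎

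## 5. Proof of Theorem B

We first show that a manifold with a contracting *flow* is a contactization.

**Lemma 5.1.** *Let $\varphi_t$, $t\in\mathbb R$, be a contact flow on $(N,\ker a_0)$, and write $\varphi_t^*a_0=e^{-m_t}a_0$. Suppose there are a compact set $N_*$ and a constant $\kappa>0$ such that, for each compact $K$ and all sufficiently large $t$,*
$$\varphi_t(K)\subset N_*,\qquad m_t|_K\ge\kappa t.$$
*Then $N$ is contactomorphic to a contactization.*

*Proof.* Let $Y$ be the generator of $\varphi_{-t}$.

**A Lyapunov function.** Choose a smooth $\chi:N\to[0,1]$ equal to $0$ on $N_*$ and to $1$ outside a compact set. Put
$$\ell=\int_0^\infty\chi\circ\varphi_t\,dt.$$
Locally the integral is over a bounded interval, so $\ell$ is smooth, and $Y\ell=\chi$. The function $\ell$ is proper, because a point with $\ell\le b$ reaches the closure of $\{\chi<1\}$ within time $b+1$.

Fix $C>1$ with $\chi=1$ on $\{\ell\ge C-1\}$. The compact set $N_1=\{\ell\le C+1\}$ is mapped into itself by $\varphi_t$ for $t\ge0$.

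**Averaging.** Write $L_Ya_0=\mu_0a_0$. Then $m_t=\int_0^t\mu_0\circ\varphi_u\,du$ and $Ym_t=\mu_0-\mu_0\circ\varphi_t$. For $\tau>0$ put
$$a=\exp\Bigl(-\frac1\tau\int_0^\tau m_t\,dt\Bigr)a_0.$$
Then $L_Ya=\mu a$, where
$$\mu=\frac{m_\tau}{\tau},\qquad Y\mu=\frac{\mu_0-\mu_0\circ\varphi_\tau}{\tau}.$$
For large $\tau$ we therefore have
$$\mu\ge\kappa,\qquad|Y\mu|<\tfrac12\mu^2\qquad\text{on }N_1.\tag{7}$$

**A Liouville hypersurface.** Put $k=a(Y)$. Cartan's formula reads $dk+i_Yda=\mu a$. Hence $Yk=\mu k$, and the derivative of $k$ along the Reeb field of $a$ is $\mu$.

So $V=\{k=0\}\cap N_1$ is a compact hypersurface transverse to the Reeb field. It is nonempty, because $k$ tends to zero along $\varphi_t$ in $N_1$. The field $Y$ is tangent to $V$ and points outward along $\partial V$. For $\lambda=a|_V$ we have $i_Yd\lambda=\mu\lambda$. Thus $(V,\lambda)$ is a Liouville domain, with Liouville field $Z=Y/\mu$.

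The Reeb flow embeds $V\times(-\delta,\delta)$ in $N$, with $a=\lambda+dz$. Consider there the contact field $Y'=Z+z\partial_z$, which extends to a complete contact field on $\widehat V\times\mathbb R$.

Write $k=zu$, so that $u|_{z=0}=\mu$. Then $Y'k=k(1+Y'u/u)$, and $Y'u/u=Y\mu/\mu^2$ at $z=0$. By (7), after decreasing $\delta$,
$$Y'(k^2)\ge k^2.$$
Also $Y'\ell=\chi/\mu+O(|z|)$.

**A common convex domain.** Put $\phi=\ell+k^2/\varepsilon^2$ and $B=\{\phi\le C\}$. For small $\varepsilon$, the compact set $B$ lies in $\operatorname{int}V\times(-\delta,\delta)$, and $|z|=O(\varepsilon)$ on $B$. At each point of $\{\phi=C\}$, either $\chi=1$ or $k^2/\varepsilon^2\ge1$. Hence on this level set, for small $\varepsilon$,
$$Y\phi=\chi+2\mu k^2/\varepsilon^2>0,\qquad Y'\phi\ge\chi/\mu+k^2/\varepsilon^2-O(\varepsilon)>0.$$
So both fields point out of $B$.

Every backward trajectory of $Y$ in $N$ enters $B$, since $\ell$ and $k$ tend to zero along it. Every backward trajectory of $Y'$ in $\widehat V\times\mathbb R$ approaches $(V\cap\{\ell\le C-1\})\times\{0\}$, so it enters $B$ too. Lemma 2.1 now gives
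$$N\cong\operatorname{int}B\cong\widehat V\times\mathbb R.\qquad∎$$

**Stabilization.** Let $U$ be non-orderable. By Proposition 2.3, it has a contraction $f$ that is contact isotopic to the identity. Choose a smooth family of contactomorphisms $f_q$, $q\in\mathbb R$, with $f_0=\mathrm{id}$ and $f_{q+1}=f\circ f_q$.

On $(U\times\mathbb R^2,\alpha+p\,dq)$ define
$$\Theta(x,q,p)=\bigl(f(x),\,q+1,\,c_f(x)p\bigr),$$
$$\Phi(x,q,p)=\bigl(f_q(x),\,q,\,c_{f_q}(x)p-\alpha(\partial_qf_q(x))\bigr).$$
These diffeomorphisms multiply the contact form by $c_f$ and $c_{f_q}$ respectively, and they satisfy
$$\Phi(x,q+1,p)=\Theta\Phi(x,q,p).$$
So $\Phi$ induces a contactomorphism from $U\times T^*S^1$, with $S^1=\mathbb R/\mathbb Z$, to $N=(U\times\mathbb R^2)/\Theta$.

On $N$, consider the contact flow $\varphi_t[x,q,p]=[x,q-t,p]$. Let $j$ be the integer with $q-t+j\in[0,1)$. Then
$$\varphi_t[x,q,p]=[f^j(x),\,q-t+j,\,c_{f^j}(x)p].$$
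Let $K$ be the compact set in the definition of the contraction, and let $N_*$ be the image of $K\times[0,1]\times[-1,1]$. By (3), each compact set is mapped into $N_*$ for all large $t$.

Any contact form on $N$ lifts to a form that is comparable to $\alpha+p\,dq$ on compact sets. So on each compact set, and for large $t$, the conformal factor of $\varphi_t$ is at most a constant times $c_{f^j}$. By (3) this is $O(2^{-t})$. Lemma 5.1 applies, and gives $U\times T^*S^1\cong\widehat V\times\mathbb R$.

**Tightness.** We use two known results.

* If $U$ is overtwisted, then so is $\bigl(U\times\mathbb R^2,\ \alpha+\frac12(p\,dq-q\,dp)\bigr)$ [CMP, Theorem 1.1 and §3].
* The boundary of a Liouville domain is tight [BEM, Ni].

Contactizations are tight. Indeed, the backward flow of $Z+z\partial_z$ moves any compact set into $\operatorname{int}V\times(-\frac12,\frac12)$. This set embeds in the open book with page $V$ and trivial monodromy, which bounds the Liouville domain $V\times D^2$.

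Suppose that $U$ is overtwisted. The map
$$(x,q,p)\mapsto\Bigl(f(x),\sqrt{c_f(x)}\,q,\sqrt{c_f(x)}\,p\Bigr)$$
preserves the kernel of $\alpha+\frac12(p\,dq-q\,dp)$. Its iterates move an overtwisted disc into $K\times D^2(\varepsilon)$, for any $\varepsilon>0$.

For small $\varepsilon$, a neighbourhood of this set contact embeds in $U\times T^*S^1$: apply the Reeb flow of $\alpha$ for time $-pq/2$ to the first coordinate. This contradicts the tightness of $\widehat V\times\mathbb R$, and proves Theorem B. ∎

A related comparison of large and small neighbourhoods is used in [HMP] to study positive loops.

## 6. Proof of Theorem C

**(1)⇒(2).** Tightness follows from Theorem B. By Theorem A, $R_+$ is a connected surface with boundary, and $\pi_1R_+\to\pi_1W$ is surjective with perfect kernel. A perfect subgroup of a free group is trivial, so this map is an isomorphism. By (5) and Whitehead's theorem, $R_+\to W$ is a homotopy equivalence.

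Thus $W$ is aspherical, and hence irreducible by the Poincaré conjecture (Perelman). If $R_+$ is a disc, then $W$ is a ball and we are done. Otherwise we apply [He, Theorem 10.2]: if $S$ is a compact connected surface, not a disc or sphere, in the boundary of a compact orientable irreducible $3$-manifold $W$, and $\pi_1S\to\pi_1W$ is an isomorphism, then $(W,S)\cong(S\times[0,1],S\times\{1\})$.

**(2)⇒(3).** Give $V=R_+$ a Liouville structure. Let $B\subset\widehat V\times\mathbb R$ be $V\times[-1,1]$, with corners rounded transversally to $Y'=Z+z\partial_z$. It is tight, and its positive boundary region is $\{z\ge0\}$. By (2), there is an orientation-preserving diffeomorphism $W\to B$ that matches the positive regions.

By Giroux's flexibility theorem [Gi], we can move $\partial B$ through surfaces transverse to $Y'$ until the characteristic foliations match as well. On a product sutured manifold, two tight contact structures with the same characteristic foliation on the boundary, divided by the suture, are isotopic relative to the boundary [To]. Hence $W\cong B$ as contact manifolds. Lemma 2.1 gives $\operatorname{int}W\cong\widehat V\times\mathbb R$.

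**(3)⇒(1).** This is [CEP, Proposition 1.9]. ∎

## 7. Proof of Corollary D

By the isotropic neighbourhood theorem [Ge, §2.5], each component of $\Lambda$ has a neighbourhood modelled on a neighbourhood of the zero section in $\mathbb R\oplus T^*\Lambda\oplus\nu$, with contact form
$$\alpha_0=dz-p\,dq+\tfrac12\omega_\nu(v,\nabla v).$$
Here $\nu$ is the symplectic normal bundle and $\nabla$ is a unitary connection on it.

The dilations $(z,p,v)\mapsto(e^tz,e^tp,e^{t/2}v)$ multiply $\alpha_0$ by $e^t$. Their generator is transverse to a small sphere bundle and has Hamiltonian $z$. So the complement $W$ of a small open disc bundle has convex boundary, and $\widehat W=M\setminus\Lambda$. It is connected, because $\Lambda$ has codimension at least two. The regions $R_\pm$ are hemisphere bundles, which deformation retract onto the two Reeb push-offs of $\Lambda$.

If $M\setminus\Lambda$ is non-orderable, Theorem A shows that the push-off $\Lambda\to M\setminus\Lambda$ is an isomorphism on homology and is surjective on $\pi_1$. In particular, $\Lambda$ is connected. If it is a point, then $W$ is contractible, so $M$ is a homotopy sphere. This proves part 1.

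Now let $M$ be an integral homology sphere, and let $d=\dim\Lambda\le n-1$ be positive. Alexander duality gives, with coefficients in $\mathbb Z$ or $\mathbb Z/2$,
$$\widetilde H_j(\Lambda)\cong\widetilde H_j(M\setminus\Lambda)\cong\widetilde H^{2n-2-j}(\Lambda).$$
The right side vanishes for $j<2n-2-d$. Since $H_d(\Lambda;\mathbb Z/2)\ne0$, we get $d=n-1$. Then $\widetilde H_j(\Lambda;\mathbb Z)=0$ for $j<d$, so $\Lambda$ is a Legendrian homology sphere. Its push-off generates $H_{n-1}(M\setminus\Lambda)\cong\mathbb Z$, so its linking number with $\Lambda$ is $\pm1$. This proves part 2.

The complement of a point in the standard sphere is the standard $\mathbb R^{2n-1}$, which is a contactization. Together with part 2, this settles the subcritical case.

Finally, suppose that a Legendrian link in the standard $S^3$ has non-orderable complement. It is a knot, and its group is cyclic by surjectivity on $\pi_1$. So it is topologically trivial. Part 2 and Bennequin's inequality give $tb=-1$. A topologically trivial Legendrian knot with $tb=-1$ is the standard unknot [EF]. Conversely, the complement of the standard unknot is $J^1S^1$ [CEP, Lemma 1.3], which is a contactization. ∎
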